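\documentclass[a4paper,12pt,reqno,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ass}{Ass}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\colim}{colim}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\one}{\mathbf 1}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
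\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\eps}{\varepsilon}

\title[Unstable homology of automorphism groups of free groups]{On the unstable homology of automorphism groups of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be an odd prime. Galatius' theorem gives the homology of $\Aut(F_n)$ in the stable range. We describe the $p$-local homology in all degrees up to $(1-o(1))n$, a range which is strictly larger than the stable one. In these degrees the relative homology of consecutive groups agrees with that of an explicit $E_\infty$-algebra, the one which classifies pointed Frobenius algebras of rank two. The isomorphism is given by the operations of an h-graph field theory. We also find every obstruction to homological stability of slope less than $1$. There is one for each $h\geq 0$, and its slope is $(2p^h-2)/(2p^h-1)$.
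\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
Hatcher and Vogtmann showed that $H_d(\Aut F_n)$ is independent of $n$ for $d$ up to about $n/2$, and rationally for $d$ up to about $4n/5$ \cite{HV,HVrational}. Galatius \cite{Galatius} identified the stable homology with that of the symmetric groups. Outside the stable range there are calculations in low rank and various families of classes, but there has been no general description.

Hepworth and Lahtinen \cite{HL} proposed to study this region by means of field theories. In their h-graph field theories, cobordisms are spaces homotopy equivalent to finite graphs, so that the homology of $\Aut F_n$ and of the holomorph $\Hol F_n=F_n\rtimes\Aut F_n$ parameterizes operations. They constructed such a theory from each compact Lie group, and used it to detect classes in $H_\ast(\Hol F_n;\F_2)$. Many more classes were found by Lahtinen \cite{Lahtinen} and, through characteristic classes, by Lahtinen and Sprehn \cite{LS}. These results are lower bounds, and they leave open how much of the unstable homology a field theory can see.

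\subsection{Statement of the main result}
We show that at odd primes, below any line of slope less than $1$, a single field theory sees all of the relative homology.

Free product makes
\[
 R=\bigoplus_{n\geq0}C_\ast(B\Aut F_n)
\]
an $E_\infty$-algebra, graded by the \emph{weight} $n$. Write $\pi_{n,d}$ for homology in weight $n$ and degree $d$, and let $\sigma\in\pi_{1,0}R$ be the class of a point. Then $\pi_{n,d}(R/\sigma)=H_d(\Aut F_n,\Aut F_{n-1})$.

Let $T_0$ be the universal $E_\infty$-algebra over which the free module on one generator $u$, of weight $1$ and degree $0$, is a non-unital $E_\infty$-algebra. Define $\sigma_0\in\pi_{1,0}T_0$ by $u^2=\sigma_0u$. Adjoin a free $E_\infty$-generator $c$ of weight $-1$ and degree $0$, and put
\[
 T=\big(T_0\otimes\Sym(c)\big)\big[(1-c\sigma_0)^{-1}\big].
\]
The module $T\oplus Tu$ is then a Frobenius algebra, with trace $1\mapsto c$, $u\mapsto1$. In section~\ref{sec:theories} we obtain from it a field theory whose operations define an $E_\infty$-map $\varphi\colon R\to T$. This map takes $\sigma$ to a unit multiple of $\sigma_0$.

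\begin{theorem}\label{thm:main}
Let $p$ be an odd prime. For every $\lambda<1$ there is a constant $\kappa$ such that
\[
 \varphi_\ast\colon H_d(\Aut F_n,\Aut F_{n-1};\Z_{(p)})\longrightarrow \pi_{n,d}(T/\sigma_0)\otimes\Z_{(p)}
\]
is an isomorphism for $d\leq\lambda n-\kappa$. In such a range we also have
\[
 H_d(\Aut F_n,\Aut F_{n-1};\F_p)\cong\bigoplus_{i,j\geq0}H_i(\Sigma_j;\F_p)\otimes\pi_{n+j,\,d-i}(T_0/\sigma_0\otimes\F_p)
\]
and $H_d(\Aut F_\infty,\Aut F_n;\Z_{(p)})\cong\pi_{n,d}(T[\sigma_0^{-1}]/T)\otimes\Z_{(p)}$.
\end{theorem}

The last isomorphism describes the third term of the long exact sequence which compares $H_d(\Aut F_n)$ with Galatius' stable groups.

The algebra $T_0$ makes no reference to free groups, and it is small. Its $E_\infty$-cells in weight $m-1$ are given by the homotopy orbits of $\Sigma_m$ on the suspended partition complex of $m$ letters (Lemma~\ref{lem:T0}). By \cite{AM}, at $p$ they occur only in the weights $p^j-1$ and $2p^j-1$.

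Our second result shows that the range in Theorem~\ref{thm:main} contains infinitely many layers of unstable phenomena. Fix an uncountable algebraically closed field $k$ of characteristic $p$, and take chains with coefficients in $k$. A module $M$ has a \emph{vanishing line of slope $\lambda$} if $\pi_{n,d}M=0$ for $d<\lambda n-\kappa$, for some $\kappa$. Call an $R$-module $M$ \emph{admissible} if its homology has countable dimension and vanishes in negative degrees, and $\pi_{n,d}(k\otimes_RM)=0$ for $d<n$. Put
\[
 \lambda_h=\frac{2p^h-2}{2p^h-1}.
\]

\begin{theorem}\label{thm:slopes}
Let $p$ be odd. For $h\geq0$ there is an $E_\infty$-$R$-algebra $K_h$ with homology $k[v_h^{\pm1}]$, where $v_h$ has weight $2p^h-1$ and degree $2p^h-2$, and $v_0=\sigma$. For $0<\lambda<1$, an admissible module $M$ has a vanishing line of slope $\lambda$ if and only if $K_h\otimes_RM=0$ for all $h$ with $\lambda_h<\lambda$.
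\end{theorem}

\subsection{Consequences}
\subsubsection{The stable range}
The module $K_h\otimes_RR/\sigma$ vanishes only for $h=0$. So mod $p$ homological stability for $\Aut F_n$ holds with slope $\lambda_1$ and with no larger slope. In particular, for $\lambda>\lambda_1$ infinitely many of the groups in Theorem~\ref{thm:main} are nonzero.

\subsubsection{Holomorphs}
The holomorph projects onto $\Aut F_n$. It also embeds in $\Aut F_{n+1}$, as the group of automorphisms which preserve $F_n$ and the coset $x_{n+1}F_n$ of the last generator.

\begin{corollary}\label{cor:hol}
Let $p$ be odd and $\lambda<1$. There is a constant $\kappa$ such that for $d\leq\lambda n-\kappa$ these two homomorphisms induce, with coefficients in $\Z_{(p)}$, an isomorphism
\[
 H_d(\Hol F_n,\Hol F_{n-1})\cong H_d(\Aut F_n,\Aut F_{n-1})\oplus H_d(\Aut F_{n+1},\Aut F_n).
\]
\end{corollary}

\subsection{Remarks on the proof}
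We must show that the cofibre of $\varphi$, reduced mod $\sigma$, has vanishing lines of all slopes below $1$. An argument with Hopf algebras shows that a failure would be visible over an $R$-algebra $K$ of one of three explicit kinds, in which a class of slope $\lambda<1$ is invertible. We do not know in advance which such algebras occur.

We therefore study the universal pointed Frobenius algebra after base change to $K$. Connectivity estimates for graphs show that it has a factor $D$ which is a perfect $K$-module, and that the Koszul dual $U$ of $D$ is a perfect $K$-module too. One may think of $D$ as the cochains on a space and of $U$ as the chains on its loop space. Both satisfy Poincar\'e duality, and when degrees are measured by $d-\lambda n$ both have dimension $\lambda$. As this dimension is less than $1$, and $U$ is a Hopf algebra in odd characteristic, $D$ is forced to have rank two. A universal property then shows that $\varphi$ becomes an equivalence over $K$.

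\subsection{Relation to the work of Randal-Williams and Wang}
The closest earlier work is that of Randal-Williams \cite{RW}. For a large class of algebras in positive characteristic he proves the existence of higher-order stability theorems with slopes tending to $1$. He also introduces the stability Hopf algebra which controls them. We use this Hopf algebra, and his reduction to it, in section~\ref{sec:detection}. For $\Aut F_n$ at odd primes, Theorem~\ref{thm:slopes} supplies the slopes and Theorem~\ref{thm:main} the groups. Wang \cite{Wang} has used the same Hopf algebra in low weights to show that the optimal slope of stability for $\Aut F_n$ with $\F_2$-coefficients is $2/3$.

\subsection{Other related work}
The use of cells to study stability is due to Galatius, Kupers and Randal-Williams \cite{GKRW}. Proposition~\ref{prop:cells}(1) is known from their work and Hepworth's \cite{Hepworth}. Our field theories are built from recent theorems of Barkan and Steinebrunner, of Bianchi, and of Bianchi and Zhang, which we quote from the preprints \cite{Bianchi,BZ} as Theorem~\ref{thm:cited}.

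The detection argument in section~\ref{sec:detection} adapts ideas of Quillen and Venkov \cite{QV}, of Miller and Wilkerson \cite{MW}, and of Benson, Iyengar, Krause and Pevtsova \cite{BIKP}. The choice of $T$ was suggested by the case of surfaces. There, semisimple field theories are governed by stable cohomology \cite{Teleman}, and a non-semisimple theory of rank two produces unstable relations \cite{PPZ}.

\subsection{Limitations}
The proof gives no explicit value for $\kappa$, and we do not know whether $\lambda=1$ is allowed. We do not compute the homology of $T_0$ in closed form. The assumption that $p$ is odd is essential to Proposition~\ref{prop:ranktwo}, and we make no claim at the prime $2$.

\subsection{Organisation of the paper}
Section~\ref{sec:graphs} contains the input from the topology of graphs, and section~\ref{sec:theories} constructs $\varphi$. Section~\ref{sec:detection} introduces the algebras $K$, and section~\ref{sec:point} determines the field theory over each of them. The results stated above are deduced in section~\ref{sec:proofs}. An appendix describes the category of $K$-modules.

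\subsection{Notation and conventions}
We use $\infty$-categories, and all constructions are derived. Complexes carry an additional $\Z$-grading by weight, and $M(1)$ is $M$ with its weights raised by one. We say that $M$ \emph{lies in} a region, such as $d\geq n$, if $\pi_{n,d}M$ vanishes outside it. It is \emph{$e$-connective} if it lies in $d\geq e$, and \emph{connective} if $e=0$. The \emph{slope} of a class in $\pi_{n,d}$ is $d/n$. The ground ring is $k$, except that the constructions of section~\ref{sec:theories} are made over $\Z$ and then extended to $k$.

An \emph{algebra} is an $E_\infty$-algebra unless stated otherwise. It is \emph{connected} if it is zero in negative weights and is the ground ring in weight $0$. For a connected algebra $B$, let $L_B$ denote the derived indecomposables. We use three standard facts \cite{GKRW}.
\begin{itemize}
\item $B$ has a natural filtration, finite in each weight, with associated graded $\Sym(L_B)$.
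\item For a map $B\to B'$, the indecomposables of $k\otimes_BB'$ are the cofibre of $L_B\to L_{B'}$.
\item A $B$-module $M$ whose weights are bounded below is built from free modules indexed by a basis of $\pi_{\ast,\ast}(k\otimes_BM)$. We call these its \emph{cells}.
\end{itemize}

\section{Graphs and cells}\label{sec:graphs}

This section locates the cells of $R$ and of some related objects. It then shows that the lowest cells of $R$ can be produced in two ways, from graphs with a marked point and from graphs with a marked loop.

\subsection{The graph model}
Let $\cG$ be the category of finite connected based graphs in which all vertices other than the basepoint $\ast$ have valence at least $3$. A morphism collapses a forest and then applies an isomorphism. The category is symmetric monoidal under wedge sum, and the weight of a graph is its first Betti number. A \emph{leg} of $G$ is a half-edge at $\ast$, and a \emph{block} is the closure of a component of $G\setminus\ast$. Since the spine of Auter space is contractible \cite{HV}, we have $R=\colim_\cG k$. Put
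\[
 P_s=\colim_{G\in\cG}C_\ast(G)^{\otimes s},\qquad
 R^{(j)}=\colim_{G\in\cG}C_\ast\big((\textstyle\bigvee_jS^1)^{\mathrm{legs}(G)}\big).
\]
In weight $n$, the $R$-module $P_s$ consists of the chains on the group $F_n^s\rtimes\Aut F_n$. The $R$-algebra $R^{(j)}$ consists of the chains on the subgroup of $\Aut F_{j+n}$ which fixes the first $j$ generators. The latter statement is the contractibility of relative outer space \cite{GL}; see also \cite[section 7]{Bianchi}.

\begin{proposition}\label{prop:cells}\leavevmode
\begin{enumerate}
\item $L_R$ lies in $d\geq n-1$, and so $k\otimes_Rk$ lies in $d\geq n$.
\item $P_1$ is the sum of $R$ and a module with cells in $d\geq n\geq1$.
\item The cofibre of $P_1\otimes_RP_1\to P_2$ has cells in $d\geq n+1\geq 2$.
\item The $R$-module $R^{(j)}$ has cells in $d\geq n$, and the cofibre of $(R^{(1)})^{\otimes_Rj}\to R^{(j)}$ has cells in $d\geq n+1$.
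\end{enumerate}
\end{proposition}

\begin{proof}
For a functor $E$ on $\cG$, let $E^\ind$ agree with $E$ on graphs with one block and vanish on the others. The Day convolution of two functors, evaluated on $G$, is a sum over the wedge decompositions of $G$. So restriction to the groupoid of isomorphisms of $\cG$ is symmetric monoidal. It is also conservative and preserves colimits, and the groupoid is freely generated by the graphs with one block. Indecomposables and cells can therefore be computed on the groupoid.

A symmetric monoidal functor $E$ restricts to the free algebra on $E^\ind$, so $L_{\colim E}=\colim E^\ind$. Now write $C_\ast(G)=k\oplus H[1]$, where $H=H_1(G)$. The module $H$ restricts to the free module on $H^\ind$. So the cells in (2) are given by $\colim H^\ind[1]$, and likewise those in (3) by $\colim(H^{\otimes2})^\ind[2]$.

Fix $n\geq1$ and filter the spine by $2n-\ell$, where $\ell$ is the number of legs. The $i$-th stage has dimension at most $i$. It is $(i-1)$-connected by the Degree Theorem of \cite{HV}. (Whether separating edges are allowed is immaterial, since collapsing them is a deformation retraction of each stage.) Hence the homology of the $i$-th stage relative to the preceding one is concentrated in degree $i$. This relative homology is a sum over the components of the $i$-th stratum.

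A collapse within a stratum does not meet $\ast$. So along a component the number of blocks is constant. The local system $H$ is trivialized by the marking. So is the set of legs, because a leg is determined by the elements of $F_n$ whose reduced loops begin with it. A graph with one block has $\ell\leq n+1$, so that $i\geq n-1$.

It follows that if $E$ is $e$-connective and is a functor of $H$ or of the set of legs, then $\colim E^\ind$ lies in $d\geq n-1+e$. This proves (1), (2) and (3). For (4), apply it to the reduced chains on $(\bigvee_jS^1)^\ell$, with $e=1$, and to the chains relative to $\bigvee_j(S^1)^\ell$, with $e=2$. These give the indecomposables of $k\otimes_RR^{(j)}$, absolute and relative to $(k\otimes_RR^{(1)})^{\otimes j}$ respectively.
\end{proof}

\subsection{The lowest cells}
There are two $R$-module maps
\[
 x\colon P_1(1)\longrightarrow R,\qquad \iota\colon R^{(1)}(1)\longrightarrow R,
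\]
induced by the inclusions into $\Aut F_{n+1}$ of $\Hol F_n$ and of the stabilizer of a generator. The first identifies the marked point of a graph with the basepoint. Both land in positive weights, and so induce maps from cells to $L_R$.

\begin{proposition}\label{prop:onto}
The maps $k\otimes_RP_1(1)\to L_R$ and $k\otimes_RR^{(1)}(1)\to L_R$ are surjective on $\pi_{n,n-1}$ for every $n$.
\end{proposition}

\begin{proof}
\emph{The map $x$.} The case $n=1$ is clear, so let $n\geq2$. A graph with one block and $n+1$ legs is a tree with its leaves identified. Let $\cT$ be the relative cubical chain complex of a component of this stratum. Its basis consists of pairs $(t,F)$. Here $t$ is a tree with leaves $0,\dots,n$ and no bivalent vertex, and $F$ is a set of edges which is still a forest after the leaves are identified. The degree is $|F|$, and the boundary either removes an edge from $F$ or collapses an inner edge in $F$. By the preceding proof, $\cT$ is $(n-1)$-connective and $H_{n-1}\cT$ surjects onto $\pi_{n,n-1}L_R$.

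For a set $S$ of leaves, let $\cT_S$ be spanned by the pairs in which $F$ contains no edge ending in $S$. Consider graphs with a distinguished non-separating leg, and collapses which do not contract it. The chains on this category form an $R$-module, which maps to $P_1(1)$ by detaching the leg from $\ast$. As before, its cells are computed by the graphs with one block. Thus $\cT_{\{i\}}\to L_R$ factors through $k\otimes_RP_1(1)$, and it suffices to prove that $\bigoplus_iH_{n-1}\cT_{\{i\}}\to H_{n-1}\cT$ is onto.

Every $t$ has two leaves adjacent to a common vertex, and $F$ cannot contain both of their edges. So $\cT=\sum_i\cT_{\{i\}}$. In the Mayer--Vietoris spectral sequence, $H_q\cT_S$ has total degree $q+|S|-1$. It is therefore enough to show that $\cT_S$ is $(n-1)$-connective whenever $S$ omits a leaf.

If $S$ omits just one leaf, then $\cT_S$ is the cone of an identity map. Otherwise we use induction on $|S|$, for all $n\geq 1$, the case $S=\emptyset$ being known. Forget a leaf in $S$, and filter $\cT_S$ by the degree of the resulting pair $(t',F')$. Here $F'$ consists of the edges of $t'$ which lie entirely in $F$. The part of the associated graded over $(t',F')$ records where the forgotten leaf is attached. It is the chain complex of a subdivision of $t'$, with the edges ending in $S$ shortened, relative to the leaves outside $S$, and shifted by $|F'|$. Its homology is naturally $\widetilde H_0(\text{leaves outside }S)$, in degree $|F'|+1$. So restoring the leaf raises both $n$ and the connectivity by one, as required.

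\emph{The map $\iota$.} The simplicial complex of partial bases of $F_n$ is a wedge of $(n-1)$-spheres \cite{SC}. Take its augmented chain complex, with a partial basis of $j$ elements in degree $j$, and form homotopy orbits for $\Aut F_n$. The sum over $n$ is a connected algebra $B$ under union of partial bases. It lies in $d\geq n$, and hence so does $L_B$.

Filter $B$ by $j$. Then $\gr^0B=R$ and
\[
 \gr^jB=\big(R^{(j)}(j)\otimes\sgn\big)_{h\Sigma_j}[j].
\]
By Proposition~\ref{prop:cells}(4), the map $\Sym_R(\gr^1B)\to\gr B$ is a map between $R$-modules with cells in $d\geq n$, and its cofibre has cells in $d\geq n+1$. So $L_B$ has a filtration whose layers are $L_R$, then $k\otimes_RR^{(1)}(1)[1]$, and then complexes lying in $d\geq n+1$. As $\pi_{n,n-1}L_B=0$, the first connecting map is onto $\pi_{n,n-1}L_R$. This map is induced by $\iota$.
\end{proof}

\section{Field theories and the comparison map}\label{sec:theories}

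Here we interpret the objects of section~\ref{sec:graphs} in terms of the universal h-graph field theory, and construct $\varphi$.

\subsection{The universal theory}
An \emph{h-graph} is a space homotopy equivalent to a finite graph. An \emph{h-graph cobordism} is a cospan $Y\to W\leftarrow Y'$ of h-graphs in which $W$ is obtained from $Y'$ by attaching finitely many cells of dimension at most $1$ \cite{HL}. These form a symmetric monoidal $\infty$-category $\mathrm{Cob}$. Let $\mathrm{Gr}$ be the full subcategory of finite sets. A \emph{Frobenius algebra} is an algebra $A$ with a trace $\eps\colon A\to\one$ for which the pairing $\eps(ab)$ is perfect.

\begin{theorem}\label{thm:cited}\leavevmode
\begin{enumerate}
\item \textup{(Barkan--Steinebrunner; see \cite[section 2]{BZ}.)} $\mathrm{Gr}$ is the free symmetric monoidal $\infty$-category on a Frobenius algebra, namely the point.
\item \textup{(\cite[Theorem B]{Bianchi} and \cite[Theorem B]{BZ}.)} The restricted Yoneda functor from $\mathrm{Cob}$ to presheaves on $\mathrm{Gr}$ is symmetric monoidal. It takes $Y$ to the tensor $Y\otimes A$, formed in algebras, where $A$ is the image of the point.
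\end{enumerate}
\end{theorem}

Give a cobordism the weight $-\chi(W,Y')$. This defines a symmetric monoidal functor $\mathrm{Gr}\to B\Z$. Let $\cU$ be the category of presheaves of complexes on the corresponding $\Z$-cover of $\mathrm{Gr}$. By (1), applied over $B\Z$, it is the free presentably symmetric monoidal category over weight-graded complexes on a Frobenius algebra $A$ with trace $A\to\one(1)$. From now on all traces have this form. In any such category write $\Gamma(M)=\Hom(\one,M)$, a weight-graded complex.

In $\cU$ the algebra $C=\Gamma(\one)$ is free on the chains on the space of connected h-graphs, and $\Gamma(A)=C\otimes R$. A \emph{pointed} Frobenius algebra is one with an algebra map $x\colon A\to\one$, and $\Mod_A(\cU)$ carries the universal example. Set
\[
 \cP=\Mod_A(\cU)\otimes_C\Z,
\]
where $C\to\Z$ sends the generators to zero. Then $\Gamma(\one)=R$ in $\cP$. We write $(A,x,\eps)$ for the pointed Frobenius algebra of $\cP$, regard $\one$ as an $A$-module through $x$, and let $I$ be the fibre of $x$.

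\begin{lemma}\label{lem:universal}
The following hold in $\cP$.
\begin{enumerate}
\item $P_s(s)$ is a summand of $\Gamma(A^{\otimes s})$. The summand $P_1(1)$ is an ideal, and a non-unital subalgebra, on which $x$ is the map of section~\ref{sec:graphs}.
\item There is an $A$-module map $\delta\colon\one(1)\to A$ with $\eps(\delta a)=x(a)$, such that $\Gamma(\one\otimes_A\delta)$ is $\iota\colon R^{(1)}(1)\to R$.
\item Let $K$ be an $R$-algebra and let $e$ be a class in $K\otimes_RP_1(1)$. For large $j$, the composite of $I^{\otimes_Aj}\to A$ with multiplication by $e$ is null as an $A$-module map in $\cP\otimes_RK$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) $\Gamma(A^{\otimes s})$ consists of the chains on the space of h-graphs with outgoing points $\ast,y_1,\dots,y_s$ and no closed component. Take the connected ones.

(2) Put $\partial=\{\ast,y\}=\partial[0,1]$. The cobordism $[0,1]\to[0,1]\leftarrow\partial$ is a cobordism under $\partial$, so it gives a module map $\delta$. Base change along $x$ identifies $y$ with $\ast$. By Theorem~\ref{thm:cited}(2), it turns $\delta$ into the cobordism $S^1\to S^1\leftarrow\ast$. On $\Gamma$ this takes a graph with a marked primitive loop and forgets the loop.

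(3) Consider the sets $\partial\sqcup S$, with $S$ finite, and all maps under $\partial$. The contravariant functor $\Hom_A(A\otimes A^{\otimes S},A)$ is given by h-graphs $W$ under $\partial$ with a map $S\to W$. Connected $W$ give a subfunctor $\Phi$ with values in $R$-modules, and $\Phi(\partial)=P_1(1)$. Extend $\Phi$ to presheaves by sending colimits to limits.

The module $\one$ is the image of the presheaf given by the simplicial interval. Let $\tilde I$ be the fibre of the map from $\partial$ to this presheaf, so that $\tilde I$ has image $I$. The skeletal filtration of $\tilde I^{\otimes j}$ has layers which are sums of reduced parts of representables with $|S|=q$, shifted by $q-j$. On such a layer, $\Phi$ is a sum of homotopy orbits of the complexes $\widetilde C_\ast(W)^{\otimes q}[j-q]$, so it is $j$-connective. Hence $\Phi(\tilde I^{\otimes j})$ is $(j-1)$-connective, and $\colim_j\Phi(\tilde I^{\otimes j})=0$. Thus $e$ dies in $K\otimes_R\Phi(\tilde I^{\otimes j})$ for large $j$.
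\end{proof}

\subsection{Frobenius algebras of rank two}
The algebra $T_0$ corepresents the functor which takes $B$ to the space of non-unital algebra structures on the $B$-module $B(1)$.

\begin{lemma}\label{lem:T0}
The algebra $T_0$ is connected and connective, and in weight $m-1$ its indecomposables are $(\Lie(m)^\vee\otimes\sgn)_{h\Sigma_m}[m-2]$. Over $k$, the group $\pi_{n,n-1}L_{T_0}$ has dimension $1$ if $n=2p^h-1$ with $h\geq0$, and is zero otherwise. The module $T_0/\sigma_0$ lies in $d\geq n/2$.
\end{lemma}

\begin{proof}
The non-unital commutative operad is the cobar construction on its bar construction. In arity $m$ the latter is given by the partition complex, and is $\Lie(m)^\vee\otimes\sgn$ in degree $m-1$ \cite{Fresse}. The endomorphism operad of $B(1)$ in arity $m$ is the weight $m-1$ part of $B$, with trivial action. So the cells of the operad give a cell structure on $T_0$ of the stated form.

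The dual of $\pi_{m-1,m-2}L_{T_0}$ is $(\Lie(m)\otimes\sgn)^{\Sigma_m}$. Since $\Lie$ consists of the primitives in $\Ass$, this is the space of primitives of length $m$ in the tensor Hopf algebra on an odd primitive generator $t$. Those primitives are spanned by $t$ and the $t^{2p^h}$.

Finally, $T_0$ is obtained from $\Sym(\sigma_0)$ by attaching cells in $d\geq n/2$. The module $\Sym(\sigma_0)/\sigma_0$ lies in this region by Nakaoka's stability theorem \cite{Nakaoka}.
\end{proof}

Say that a pointed Frobenius algebra has \emph{rank two} if $\eps$ restricts to an equivalence from the fibre of $x$ to $\one(1)$. Such an algebra amounts to a non-unital algebra structure on $\one(1)$ together with an element $c=\eps(1)$, subject to the invertibility of the matrix $\left(\begin{smallmatrix}c&1\\1&\sigma_0\end{smallmatrix}\right)$. Thus $\Mod_T$ carries the universal example $D_T=T\oplus Tu$. In it,
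\begin{equation}\label{eq:delta}
 \delta=\frac{u-\sigma_0}{1-c\sigma_0}.
\end{equation}
Since $\sigma_0$ acts nilpotently on $T_0/\sigma_0$, we have $T/\sigma_0\simeq T_0/\sigma_0\otimes\Sym(c)$. This lies in $d\geq n/2$, and it is finitely generated in each bidegree.

\subsection{The comparison map}
Let $A'$ be the universal Frobenius algebra in the second factor of $\Mod_T\otimes\cU$. The product $D_T\times A'$, pointed through $D_T$, is classified by a functor
\begin{equation}\label{eq:functor}
 \Mod_A(\cU)\longrightarrow\Mod_T\otimes\cU .
\end{equation}
It induces a map $C\otimes R\to T\otimes C$.

\begin{lemma}\label{lem:shear}
The $T$-linear extension $T\otimes C\to T\otimes C$ of the restriction of this map to $C$ is an equivalence.
\end{lemma}

\begin{proof}
The product of Frobenius algebras makes $C$ a bialgebra. Our map is a base change of the shear map $C\otimes C\to C\otimes C$, which we may test over each prime field. The ring $\pi_{\ast,0}C$ is polynomial on the connected graphs. Such a graph evaluates to the trace of a power of the handle element, which is additive on products. So these generators are primitive, and $\pi_{\ast,0}C$ is a Hopf algebra. A non-negatively graded bialgebra whose degree $0$ part is a Hopf algebra has an antipode. So the shear map is invertible.
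\end{proof}

\begin{definition}
The map $\varphi\colon R\to T$ is obtained by applying $-\otimes_C\Z$ to $C\otimes R\to T\otimes C$, and identifying the target with $T$ by Lemma~\ref{lem:shear}.
\end{definition}

In other words, $\varphi$ evaluates a based graph in the field theory of $D_T\times A'$, where $A'$ serves to cancel the values of closed graphs. By \eqref{eq:delta}, $\varphi(\sigma)=x(\delta)=-\sigma_0/(1-c\sigma_0)$. We now return to the ground field $k$, and let $T\to T_0$ be the map with $c\mapsto0$.

\begin{proposition}\label{prop:admissible}
The composite $R\to T\to T_0$ is surjective on $\pi_{n,n-1}$ of indecomposables, and $T$ is an admissible $R$-module.
\end{proposition}

\begin{proof}
In any monoidal category, an object with a map $\delta$ to the unit is a non-unital $E_1$-algebra under $a\cdot b=\delta(a)b$, and $\delta$ is multiplicative. Apply this to $\delta$ in $\Mod_A(\cP)$. We obtain an $E_1$-algebra $\one\oplus\one(1)$ which maps to $A$, and so is augmented by $x$. It lies in the subcategory $\Mod_R$ generated by the unit. By \eqref{eq:delta}, its base change along $\varphi$ is the augmented $E_1$-algebra $D_T$.

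A nonzero functional $Q$ on $\pi_{n,n-1}L_{T_0}$ gives a map from $T_0$ to the square-zero extension $k\oplus k(n)[n-1]$. It thus gives a first-order deformation of the augmented algebra $k\oplus ku$. The class of the underlying $E_1$-deformation is the image of $Q$ under the injection
\[
 (\Lie(n+1)\otimes\sgn)^{\Sigma_{n+1}}\longrightarrow(\Ass(n+1)\otimes\sgn)^{\Sigma_{n+1}},
\]
so it is nonzero. But this $E_1$-algebra is defined over $R$. Hence $Q$ does not vanish on $L_R$, which proves the first claim.

It follows that the cofibre of $L_R\to L_{T_0}$ lies in $d\geq n$, and so $k\otimes_RT_0$ does too. Put $M=k\otimes_RT$. It is a retract of $k\otimes_RT/\sigma$, so it is connective and lies in $d\geq n/2$. Filter it by the modules $M\otimes_{\Sym(c)}\Sym^{\geq j}(c)$. The $j$-th of these lies in $d\geq(n+j)/2$, so the filtration is finite in each bidegree. Its layers $(k\otimes_RT_0)\otimes\Sym^j(c)$ lie in $d\geq n$. So $M$ lies in $d\geq n$.
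\end{proof}

\section{Detecting vanishing lines}\label{sec:detection}

We now show that the absence of a vanishing line is witnessed by a periodic $R$-algebra of a simple kind. Fix $0<\lambda<1$.

\subsection{The stability Hopf algebra}
Following \cite{RW}, let $\Delta=\bigoplus_n\pi_{n,n}(k\otimes_Rk)$. It is a connected Hopf algebra of finite type, graded commutative with respect to the weight. The primitive elements of weight $m$ in the dual $\Delta^\vee$ are the functionals on $\pi_{m,m-1}L_R$.

For any such Hopf algebra $\Delta'$, let $r(\Delta')$ be its cobar construction. This is an algebra with $\pi_{n,d}r(\Delta')=\Ext_{\Delta'}^{n-d,n}(k,k)$. The terms of the cosimplicial algebra $k^{\otimes_R(\bullet+1)}$ lie in $d\geq n$, and truncating them to the line $d=n$ gives an algebra map $R\to r(\Delta)$.

A connected Hopf algebra is cofree over any quotient Hopf algebra \cite{MM}. So for quotients $\Delta\to\Delta'\to\Delta''$ we have
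\begin{equation}\label{eq:cotensor}
 \pi_{\ast,\ast}\big(k\otimes_Rr(\Delta')\big)=\pi_{\ast,\ast}(k\otimes_Rk)\,\square_{\Delta'}\,k,\qquad
 k\otimes_{r(\Delta')}r(\Delta'')=\Delta'\,\square_{\Delta''}\,k.
\end{equation}

\begin{lemma}\label{lem:descent}
Let $B\to B'$ be either $R\to r(\Delta)$, or $r(\Delta')\to r(\Delta'')$ for a quotient which is bijective in weights less than $1/(1-\lambda)$. Let $M$ be a connective $B$-module. If $B'\otimes_BM$ has a vanishing line of slope $\lambda$, then so does $M$.
\end{lemma}

\begin{proof}
By \eqref{eq:cotensor}, the fibre $J$ of $B\to B'$ has cells in $d\geq\max(1,\lambda n)$. The modules $J^{\otimes_Bj}\otimes_BM$ filter $M$, and their connectivity tends to infinity. Each layer $J^{\otimes_Bj}\otimes_BB'\otimes_BM$ vanishes below the given line.
\end{proof}

\begin{lemma}\label{lem:selfmap}
Let $M$ be a connective $B$-module, and let $b$ be a class in $B$ of positive weight and slope $\mu\geq0$. Suppose that $M/b$ has a vanishing line of slope $\lambda$. Then $M$ has one of slope $\min(\lambda,\mu)$. If $M[b^{-1}]=0$, then $M$ has one of slope $\lambda$.
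\end{lemma}

\begin{proof}
For the first claim we may assume $\mu>0$. Being connective, $M/b$ has a vanishing line of slope $\min(\lambda,\mu)$. A class of $M$ below this line is $b$ times a class of smaller degree which is again below the line. So it is zero. For the second claim we may assume $\mu<\lambda$. Then $b$ preserves the region sufficiently far below the line of slope $\lambda$, and acts injectively there.
\end{proof}

\subsection{Points}
Let $X$ and $Y$ denote commuting primitive generators of even and odd weight respectively.

\begin{definition}
A \emph{point} is a Hopf algebra map $\Theta\to\Delta^\vee$ which is nonzero on the generators, where $\Theta$ is one of
\[
 k[Y]/(Y^2),\qquad k[X]/(X^p),\qquad k[X,Y]/(Y^2-X^p).
\]
We call the point \emph{odd}, \emph{even} or \emph{mixed} accordingly. Let $Q$ be the generator of lowest weight, let $m$ be its weight, and let $z\in\pi_{m,m-1}r(\Theta^\vee)$ be the dual class.
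\end{definition}

At an odd point the homology of $r(\Theta^\vee)$ is $k[v]$, with $v=z$. At the other points it is $\Lambda[z]\otimes k[v]$. For an even point $v$ is the $p$-fold Massey power $b\in\pi_{pm,pm-2}$ of $z$. For a mixed point $v$ is dual to $Y$, and $v^2=\pm b$. The \emph{algebra} of the point is the $R$-algebra
\[
 K=r(\Theta^\vee)[v^{-1}],
\]
and its \emph{slope} is the slope of $v$, which lies in $[0,1)$. We will use the fact that, in a cobar construction, the Massey power of the class $z$ of an even primitive element is up to sign the lowest Dyer--Lashof operation on $z$ \cite[section 11]{May}.

\begin{proposition}\label{prop:detect}
Suppose that there are no even or mixed points. If an admissible module $M$ has no vanishing line of slope $\lambda$, then $K\otimes_RM\neq0$ for some odd point of slope less than $\lambda$.
\end{proposition}

\begin{proof}
Call a weight \emph{low} if it is at most $p/(1-\lambda)$. By Lemma~\ref{lem:descent}, there is a quotient $\Delta'$ of $\Delta$ for which $M'=r(\Delta')\otimes_RM$ has no vanishing line of slope $\lambda$. Choose one whose total dimension in low weights is minimal. This $\Delta'$ has a nonzero primitive of low weight, by Lemma~\ref{lem:descent} applied to $\Delta'\to k$.

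Let $\xi$ be any such primitive. By minimality, $r(\Delta'/(\xi))\otimes_RM$ has a vanishing line of slope $\lambda$. By Lemma~\ref{lem:descent}, the weight of $\xi$ is then less than $1/(1-\lambda)$. So $\xi^p$ again has low weight, and it follows that $\xi$ is nilpotent. Let $z_\xi$ be the class of $\xi$ in $r(\Delta')$. Let $b_\xi$ be $z_\xi$ if $\xi$ is odd, and its Massey power if $\xi$ is even.

Call $\xi$ \emph{basic} if $\xi^p=0$, and in that case let $\Lambda$ be the Hopf subalgebra which it generates. Then $r(\Lambda)/b_\xi$ is built from at most two shifts of $k$, and $r(\Delta')\otimes_{r(\Lambda)}k=r(\Delta'/(\xi))$. So $M'/b_\xi$ has a vanishing line of slope $\lambda$. By Lemma~\ref{lem:selfmap}, $b_\xi$ has slope $\mu<\lambda$, the module $M'$ has a vanishing line of slope $\mu$, and $M'[b_\xi^{-1}]\neq0$. Thus $\mu$ is the largest slope of a vanishing line for $M'$, and is the same for all basic elements.

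If $\xi'$ is also basic, then $b_{\xi'}$ acts invertibly on $M'[b_\xi^{-1}]$, because $M'/b_{\xi'}$ has a vanishing line of slope $\lambda>\mu$. Suppose that $\xi$ and $\xi'$ are independent and of the same parity, hence of the same weight. For $a\in k$, the class $b_{\xi'-a\xi}$ is $b_{\xi'}-ab_\xi$ or $b_{\xi'}-a^pb_\xi$. So $b_{\xi'}b_\xi^{-1}$ is an operator with empty spectrum on a nonzero vector space of countable dimension. This is impossible, as $k$ is uncountable and algebraically closed. Up to scalars there is therefore at most one basic element of each parity.

Assume first that all nonzero primitives of low weight are basic. Then in low weights $\Delta'^\vee$ is generated by at most two elements, an even $X$ and an odd $Y$, dual to primitives $\xi$ and $\eta$. Both are primitive for reasons of weight and parity. There are three cases.

\emph{Only $Y$ occurs.} As $z_\eta^2\neq0$, we have $Y^2=0$. This is an odd point of slope $\mu$, and $\Delta'\to\Theta^\vee$ is bijective in low weights. Lemmas~\ref{lem:descent} and~\ref{lem:selfmap} give $K\otimes_RM\neq0$, as required.

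\emph{Only $X$ occurs.} As $b_\xi\neq0$, we have $X^p=0$. This is an even point, contrary to hypothesis.

\emph{Both occur.} Equality of slopes gives $p|X|=2|Y|$. If $z_\xi z_\eta$ were zero, then $z_\xi$ would vanish in the algebra $r(\Delta')[z_\eta^{-1}]$, and hence so would $b_\xi$. This is not the case, so there is a relation in weight $|X|+|Y|$. A relation of lowest weight is primitive in the free algebra on $X$ and $Y$, and the only candidate up to this weight is $[X,Y]$. So $X$ and $Y$ commute. The next relations lie in the span of $X^p$ and $Y^2$. The nonzero classes $b_\xi$ and $z_\eta^2$ are the two coordinate functions on this space of relations. Hence some relation involves both terms. After rescaling we have a mixed point, contrary to hypothesis.

It remains to exclude a primitive $\xi$ for which $\xi^p$ is nonzero and basic. The Frobenius endomorphism of $\Delta'$ takes $b_\xi$ to the non-nilpotent class $b_{\xi^p}$. It factors through the quotient $\Delta'_{\mathrm{ev}}$ by the ideal generated by the odd elements. So $b_\xi$ is non-nilpotent in $r(\Delta'_{\mathrm{ev}})$, and its slope is less than $\mu$. In particular $r(\Delta'_{\mathrm{ev}})$ has no vanishing line of slope $\lambda$.

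Now repeat the argument with $M=R$, allowing only quotients of $\Delta'_{\mathrm{ev}}$. This time $M'$ is the ring $r(\Delta')$ itself. It has a vanishing line of slope $\mu$, so it has no non-nilpotent class of smaller slope. Hence all nonzero primitives of low weight are basic. They are all even, and we obtain an even point, contrary to hypothesis.
\end{proof}

\section{The field theory at a point}\label{sec:point}

Throughout this section $K$ is the algebra of a point, of any of the three kinds, and $\lambda$ is its slope. We assume $\lambda>0$, so that $\pi_{1,0}K=0$.

\begin{theorem}\label{thm:point}
The map $K\to K\otimes_RT$ is an equivalence.
\end{theorem}

We work in $\cC=\cP\otimes_RK$. Its unit is compact and $\Gamma(\one)=K$, so the subcategory generated by the unit is $\Mod_K$. The proof has four steps, one in each subsection. We split a factor $D$ off $A$, show that its Koszul dual is finite, deduce that $D$ has rank two, and apply the universal property of $T$.

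We make constant use of Proposition~\ref{prop:pure}. Every $K$-module is a sum of \emph{pure} modules, each of which has a \emph{phase}. The module $K(n)[d]$ has phase $d-\lambda n$, and maps cannot lower the phase. The negative of the phase is called the \emph{depth}. At an odd point $K$ is a graded field, and all of this is evident.

\subsection{Splitting off a finite factor}

\begin{proposition}\label{prop:factor}
In $\cC$ there is a decomposition $A=D\times A''$ of Frobenius algebras such that $x$ factors through $D$ and the following hold.
\begin{enumerate}
\item $D$ is a perfect $K$-module, and $K\otimes_RP_1(1)\to D$ is an equivalence.
\item The fibre $\bar D$ of $x\colon D\to K$ is $K(1)\oplus V$, where $K(1)$ is given by $\delta$, the phases of $V$ lie strictly between $-\lambda$ and $0$, and $V\cong V^\vee(1)$.
\item The $D$-module map $\bar D^{\otimes_Dj}\to D$ is null for large $j$.
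\end{enumerate}
\end{proposition}

\begin{proof}
Put $J=K\otimes_RP_1(1)$, an ideal in $\Gamma(A)$. By Proposition~\ref{prop:onto}, there is a class in $\pi_{m,m-1}(k\otimes_RP_1(1))$ on whose image $Q$ takes the value $1$. In weights at most $m$, the algebra $r(\Theta^\vee)$ is $k\oplus kz$. Since $P_1(1)$ has positive weights, the class lifts to $r(\Theta^\vee)\otimes_RP_1(1)$, and $x$ takes the lift to $z$. At an odd point $z$ is a unit. At the other points a Dyer--Lashof operation turns $z$ into a unit. So in all cases there is a class $e\in\pi_{0,0}J$ with $x(e)=1$.

Let $q\colon A\to\tilde A$ be the cofibre of the counit $\Gamma(A)\otimes_K\one\to A$. Then $\Gamma(\tilde A)=0$, and so $\Hom(A,\tilde A)=\End(\tilde A)$. Multiplication by $e$ corresponds under duality to the coproduct of $e$, which lies in the summand $K\otimes_RP_2(2)$ of $\Gamma(A\otimes A)$. The map from this summand to $\Hom(A,\tilde A)(1)$ factors through the cofibre $Z$ of
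\[
 J\otimes_KJ\longrightarrow K\otimes_RP_2(2).
\]
So the endomorphism $\tilde e$ of $\tilde A$ induced by $e$ is the image of a map $\theta\colon K\to Z(-1)$ under a $K$-linear map $Z(-1)\to\End(\tilde A)$. By Proposition~\ref{prop:cells}(3), the phases of $Z(-1)$ are at least $1-\lambda$. Hence $\theta^{\otimes j}=0$ once $j(1-\lambda)\geq1$, and then $\tilde e^j=0$.

Thus $qe^j=0$. Since $A$ is compact, multiplication by $e^j$ factors through a perfect $K$-module. In particular it has finite rank on $\pi_{0,0}\Gamma(A)$, so $e$ is algebraic over $k$. There is therefore an idempotent $e_1\in e^jk[e]$ with $x(e_1)=1$. Put $D=e_1A$. It is a retract of a perfect $K$-module, and so is one itself.

Lemma~\ref{lem:universal}(3), applied to $e_1$, gives (3). As $1-e_1$ comes from $I$, the same lemma shows that $1-e_1$ annihilates the homology of $J$. Since $e_1$ lies in the ideal $J$, we obtain (1). By Proposition~\ref{prop:cells}(2), $D$ is the sum of $K(1)$, given by $\delta$, and of modules of phase greater than $-\lambda$. Now (2) follows from the duality $D\cong D^\vee(1)$ and the equation $x(\delta)=\sigma=0$.
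\end{proof}

\subsection{The Koszul dual}
Put $O=K\otimes_DK$ and $U=\Hom_D(K,K)=O^\vee$. The bar filtration of $O$ has layers $(\bar D[1])^{\otimes s}$, whose phases are at least $s(1-\lambda)$. So $O$ is the sum of $K$ and of one perfect pure module in each positive phase. It is a commutative Hopf algebra in the homotopy category. Filter $U$ by the submodules $U_{\leq a}$ of depth at most $a$. Then $\gr U$ is a connected Hopf algebra in the category of graded pure modules.

\begin{proposition}\label{prop:finite}
The module $U$ is perfect, its depths lie in $[0,\lambda]$, and its part of depth $\lambda$ is $K(1)$. Moreover $D\simeq\Hom_U(K,K)$.
\end{proposition}

\begin{proof}
Applying $\Hom_D(-,K)$ to $\delta$ gives a $U$-module map $f\colon K(1)\to U$. Its underlying map is adjoint to $K\otimes_D\delta\colon O(1)\to K$, which is $K\otimes_R\iota$ by Lemma~\ref{lem:universal}(2). By Proposition~\ref{prop:onto} and the first paragraph of the preceding proof, the image of this map contains $z$. So the underlying map of $f$ is nonzero. Let $j$ be least such that it factors through $U_{\leq j}$. Then $0\leq j\leq\lambda$.

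We claim that $f$ lifts to a map of filtered modules, with $K(1)$ placed in filtration $j$. Filtered and unfiltered module maps are both computed by totalizing the complexes of maps $U^{\otimes s}(1)\to U$. For each $s$, the cofibre of the comparison between the two is built by extensions and limits from the complexes
\[
 \Hom_K\big(\gr^a(U^{\otimes s})(1),\;U/U_{\leq a+j}\big),
\]
taken in weight $0$. The source has phase $-a-\lambda$, and the target has phases less than $-a-j$. Since $\lambda<1$, these complexes have no homology in positive degrees. So the only obstruction to lifting occurs for $s=0$, and it vanishes by the choice of $j$.

We obtain a map from $K(1)$ to the part of $\Hom_{\gr U}(K,\gr U)$ in grading $j$, and its composite to $\gr^jU$ is nonzero. That part is the totalization of a cosimplicial pure module of phase $-j$. So it is the sum of the socle of $\gr U$ in depth $j$ and of a module of phases at most $-j-1$. The latter receives no map from $K(1)$. Hence the socle is nonzero in depth $j$. By Lemma~\ref{lem:hopf}(1), $\gr U$ vanishes in depths greater than $j$. Thus $U$ and $O$ are perfect.

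By Proposition~\ref{prop:factor}(3), $D$ is a retract of a finite iterated extension of the modules $K\otimes_D\bar D^{\otimes_Di}$. These are perfect $K$-modules, since $O$ is. So $D$ lies in the thick subcategory of $\Mod_D$ generated by the shifts of $K$, and on this subcategory $\Hom_D(-,K)$ is fully faithful as a functor to $U$-modules. Therefore
\[
 \Hom_U(K,K)\simeq D,\qquad\Hom_U(K,U)\simeq\Hom_D(K,D)\simeq K(1).
\]
Let $\Omega$ be the deepest part of $U$. By Lemma~\ref{lem:hopf}(2), the projection $U\to\Omega$ induces an equivalence $U\simeq\Hom_K(U,\Omega)$ of $U$-modules. Hence $\Omega\simeq\Hom_U(K,U)\simeq K(1)$.
\end{proof}

\subsection{The factor has rank two}
The following estimate applies to both $D$ and $U$.

\begin{lemma}\label{lem:estimate}
Let $B$ be an augmented $E_1$-algebra over $K$ whose augmentation ideal is perfect, with depths in $(0,\lambda]$. Then $\Hom_B(K,K)$ is the sum of $K$ and a module with a complete filtration, whose layers are the pure parts of $\Ext^s_{\gr B}(K,K)[-s]$ for $s\geq1$. If $\gr B$ is generated in depths at most $\gamma$, then the phases of this module are at most $\gamma-1$.
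\end{lemma}

\begin{proof}
The depth filtration of $B$ induces an exhaustive filtration of $K\otimes_BK$, with associated graded the bar construction of $\gr B$. In each grading this is a finite complex of pure modules of one phase, so it splits into its homology. Dualizing gives the first claim. The minimal resolution shows that $\Tor_s^{\gr B}(K,K)$ has depths at most $\gamma+(s-1)\lambda$. So the layers have phases at most $\gamma+(s-1)\lambda-s\leq\gamma-1$.
\end{proof}

\begin{proposition}\label{prop:ranktwo}
$V=0$. Hence $D$ has rank two.
\end{proposition}

\begin{proof}
Suppose that $V\neq0$. Let $\gamma$ be the greatest depth of an algebra generator of $\gr U$, and put
\[
 \alpha=1-\gamma,\qquad\beta=\lambda-\gamma.
\]
By Lemma~\ref{lem:estimate} for $B=U$, and the self-duality of $V$, the phases of $V$ lie in $[\alpha-\lambda,-\alpha]$. So $\alpha\leq\lambda/2$, and therefore $\gamma>1/2>\beta$.

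Let $\Pi\neq0$ be the module of primitives of phase $\gamma$ in $\gr O$. Its square is zero, because $2\gamma>\lambda$. Taking the coproduct shows that the symmetry of $\Pi\otimes\Pi$ is $-1$. By duality this relation makes $\Pi^\vee\otimes\Pi$ a retract of $K$, so $\Pi$ is invertible. Now $\Lambda=K\oplus\Pi$ is a Hopf subalgebra of $\gr O$. By Lemma~\ref{lem:hopf}(3), $\gr U$ is free over a Hopf subalgebra $H$, with $\gr U\otimes_HK=\Lambda^\vee$.

The deepest part of $H$ is $\Omega=\Pi(1)$, of depth $\beta$. The symmetry of $\Omega\otimes\Omega$ is $-1$. Since $p$ is odd, $\Omega\not\cong K$, and hence
\[
 \beta>0.
\]
Note also that $U$ has no part of depth strictly between $\beta$ and $\gamma$. We obtain a contradiction in each of two cases.

\emph{Case 1: $\gamma\geq2/3$.} Then $\beta<1/3$ and $2\beta<\gamma$. So $U'=U_{\leq\beta}=U_{\leq2\beta}$ is a subalgebra of $U$ in the homotopy category, and $\gr U'=H$. By Lemma~\ref{lem:hopf}(2), the pairing $U'\otimes U'\to U'\to\Omega$ is perfect. Under it the augmentation corresponds to a nonzero map $w\colon\Omega\to U'$, on which $U'$ acts through the augmentation. The augmentation of $w$ is a map $\Omega\to K$, which is zero by Proposition~\ref{prop:pure}(4). Hence $w^2=0$.

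The bar filtration of $O$ dualizes to a multiplicative decreasing filtration $U^{(s)}$ of $U$. Its associated graded is the tensor algebra on $W=(\bar D[1])^\vee$. The phases of $U^{(s)}$ are at most $s(\lambda-1)$. So there is a largest $s$ for which $w$ lifts to $U^{(s)}$, and a lift has nonzero image $\bar w\colon\Omega\to W^{\otimes s}$. By Proposition~\ref{prop:pure}(4), $\bar w\otimes\bar w\neq0$. So the square of the lift is a nonzero map $\Omega^{\otimes2}\to U^{(2s)}$. As $w^2=0$, it factors through $(U/U^{(2s)})[-1]$. The phases of this module are at most $-1<-2\beta$, which is a contradiction.

\emph{Case 2: $\gamma<2/3$.} Then $\alpha>1/3$. Put $E=\Pi[-1]$, of phase $-\alpha$. Resolving $K$ by the $\gr U$-modules $\Lambda^\vee\otimes\Pi^{-i}$ shows that each layer of $\bar D$ in Lemma~\ref{lem:estimate} is a summand of
\[
 \bigoplus_{i+s\geq1}E^{\otimes i}\otimes\Ext^s_H(K,K)[-s].
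\]
The term with $(i,s)=(1,0)$ is $E$. All other terms have phases at most $\max(-2\alpha,\beta-1)$, which is less than $\alpha-\lambda$. So for a module $N$ whose phases are at least $\alpha-\lambda$, if there is a nonzero map $N\to V$ then there is a nonzero map $N\to E$.

Taking $N=V$ gives a nonzero map $V\to E$, and by duality a nonzero map $E^\vee(1)\to V$. Taking $N=E^\vee(1)$ now gives a nonzero map $E^\vee(1)\to E$. It raises the phase by $\lambda-2\alpha<1/3$. By Proposition~\ref{prop:pure}(4), $\lambda=2\alpha$.

Thus $V$ is pure of depth $\lambda/2$. As the pairing on $V$ is perfect, $V$ generates $\gr D$. By Lemma~\ref{lem:estimate} for $B=D$, all positive depths in $U$ are at least $1-\lambda/2>1/2$. But $\Omega$ has depth $\beta$, and $0<\beta<1/2$. This is a contradiction.

So $V=0$. Since $\eps(\delta)=1$, the map $\eps\colon\bar D\to K(1)$ is an equivalence.
\end{proof}

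\subsection{Applying the universal property}
\begin{proof}[Proof of Theorem~\ref{thm:point}]
Consider a functor from $\Mod_A(\cU)$ classifying a pointed Frobenius algebra $A$. Its extensions along \eqref{eq:functor} form the discrete set of idempotents $e\in\pi_{0,0}\Gamma(A)$ such that $x(e)=1$ and $eA$ has rank two.

In any category under $\cC$, the idempotent $e_1$ is such an element, by Proposition~\ref{prop:ranktwo}. It is the only one. Indeed $\sigma=0$ there, so by \eqref{eq:delta} the kernel of $x$ on the homology of $\Gamma(eA)$ has square zero. If $e$ and $e'$ are two such idempotents, then $e-ee'$ is an idempotent in that kernel. So $e=ee'$, and by symmetry $e=e'$.

It follows that the base change of \eqref{eq:functor} to $\cC$ is an equivalence. On endomorphisms of the unit this base change is the map
\[
 K\longrightarrow(T\otimes C)\otimes_{C\otimes R}K=T\otimes_RK.\qedhere
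\]
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

We first use Theorem~\ref{thm:point} to list the points.

By Lemma~\ref{lem:T0}, the primitives in the dual of the stability Hopf algebra of $T_0$ have a basis $Q_0,Q_1,\dots$, with $Q_h$ of weight $2p^h-1$. The square $Q_h^2$ is primitive of even weight, so it is zero. By Proposition~\ref{prop:admissible}, the image of $Q_h$ in $\Delta^\vee$ is nonzero. It therefore defines an odd point, of slope $\lambda_h$. Let $K_h$ be its algebra. We may scale $Q_0$ so that $v_0=\sigma$.

\begin{proposition}\label{prop:points}
Up to rescaling, these are the only points.
\end{proposition}

\begin{proof}
A point of slope $0$ is odd with $m=1$, and $\Delta$ is one-dimensional in weight $1$. For a point of positive slope, Theorem~\ref{thm:point} shows that $R\to K$ factors through $T$. Since $\pi_{-1,0}K=0$, it factors further through $T_0$.

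Discard the negative weights of $K$ and divide out the weights above $m$. The result is the square-zero algebra $k\oplus kz$, and the map from $R$ to it represents $Q$. As this map factors through $T_0$, the element $Q$ comes from a functional on $\pi_{m,m-1}L_{T_0}$. So $Q$ is a multiple of some $Q_h$. In particular $m$ is odd, and so the point is odd.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slopes}]
Propositions~\ref{prop:detect} and~\ref{prop:points} show that the vanishing of the modules $K_h\otimes_RM$ is sufficient. Conversely, by \eqref{eq:cotensor} the algebra $r(\Theta^\vee)$ of an odd point has $R$-cells in $d\geq n\geq0$. So if $M$ has a vanishing line of slope $\lambda$, then so does $r(\Theta^\vee)\otimes_RM$. Inverting a class of smaller slope then gives zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $M$ be the cofibre of $R/\sigma\to T/\sigma$, taken over $k$. It is admissible by Proposition~\ref{prop:admissible}. We have $K_0\otimes_RM=0$ because $\sigma$ is invertible in $K_0$, and $K_h\otimes_RM=0$ for $h\geq1$ by Theorem~\ref{thm:point}. By Theorem~\ref{thm:slopes}, $M$ has a vanishing line of every slope less than $1$.

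The same is then true over $\F_p$. It is true over $\Z_{(p)}$ because the integral cofibre has finitely generated homology in each bidegree. This proves the first assertion. The second follows from $T/\sigma_0\simeq T_0/\sigma_0\otimes\Sym(c)$. For the third, note that $R[\sigma^{-1}]/R$ has an exhaustive filtration with layers $(R/\sigma)(-j)$ for $j\geq1$, and that the same holds for $T$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hol}]
The two homomorphisms induce the map $(\eps,x)\colon P_1\to R\oplus R(-1)$. For $h\geq1$, Propositions~\ref{prop:factor}(1) and~\ref{prop:ranktwo} identify its base change to $K_h$ with a shift of the equivalence $D\to K_h(1)\oplus K_h$. Its cofibre mod $\sigma$ is admissible by Proposition~\ref{prop:cells}(2). We conclude as in the previous proof.
\end{proof}

\appendix

\section{Pure modules}

This appendix proves the facts about $K$-modules used in section~\ref{sec:point}. At even and mixed points, the pure modules form a graded version of the Verlinde category; see for example \cite{Ostrik}.

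\begin{proposition}\label{prop:pure}
Let $K$ be the algebra of a point of slope $\lambda$. There is a class of \emph{pure} $K$-modules, each nonzero one having a \emph{phase} in a fixed discrete subgroup of $\mathbb Q$, with the following properties.
\begin{enumerate}
\item $K(n)[d]$ is pure of phase $d-\lambda n$. Every module is a sum of perfect pure modules.
\item A nonzero map between pure modules raises the phase by an amount in $[0,1)$. The pure modules of a given phase form a semisimple abelian category, closed under sums and products.
\item Tensor products and duals of pure modules are pure. Phases add under tensor product and change sign under duality.
\item Let $w\colon\Omega\to M$ be nonzero, where $\Omega$ is invertible of phase $a$ and the phases of $M$ are less than $a+1/3$. Then $w\otimes w\neq0$. If $M$ is invertible, then its phase is $a$.
\end{enumerate}
\end{proposition}

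\begin{proof}
At an odd point every module is free, and the claims are clear.

At an even point, $\Mod_K$ is the stable category of graded $k[X]/(X^p)$-modules, where $X$ lowers the weight by $m$. The trivial module in weight $n$ corresponds to $K(n)[n]$. Every object is a sum of Jordan blocks $L_i$ of sizes $1\leq i\leq p-1$. Define the phase of a block to be $1-\lambda=2/(pm)$ times the mean of its weights. Call a sum of blocks of equal phase pure. Suspension replaces a block by a complementary block whose mean weight is larger by $pm/2$. This gives (1).

For $2\leq i\leq p-1$ we have $L_2\otimes L_i=L_{i-1}\oplus L_{i+1}$, where the two summands have the same mean weight, and $L_p$ is zero in the stable category. So every block is a shift of a summand of a power of $L_2$, and these powers are pure. This gives (3) for blocks.

A nonzero map $K\to L_i$ is an inclusion of the socle, and it raises the phase by $(i-1)/p$. Together with duality, this gives the first claim of (2) and semisimplicity. There are only finitely many blocks of a given phase up to isomorphism, they are dualizable, and a product of modules which are free on generators in $\pi_{0,0}$ is again of this form. So products of pure modules of one phase are pure. This completes (2) and (3).

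Since $L_i$ has categorical dimension $\pm i$, the invertible blocks are those of sizes $1$ and $p-1$. These are the shifts of $K$. So in (4) we may assume $\Omega=K$. Some component of $w$ is the socle of a block $L_i$ with $(i-1)/p<1/3$. Then $2i-2<p-1$, so $X^{p-1}$ annihilates $L_i\otimes L_i$. Hence the square of the socle is stably nonzero. If $M$ is invertible, then $i$ is $1$ or $p-1$. The second value is excluded because $(p-2)/p\geq1/3$.

At a mixed point, the quotient $\Theta\to k[X]/(X^p)$ gives a map $K'\to K$, where $K'$ is of the kind just treated. As a $K'$-module, $K$ is free on $1$ and $v$, both of phase $0$, and $v^2=\pm b$. Since $2$ is invertible, $K$ is separable over $K'$. So every $K$-module $M$ is a retract of $K\otimes_{K'}M$. Call the base changes of pure $K'$-modules pure. Maps between the base changes of $L$ and $L'$ are $K'$-maps $L\to L'\oplus L'v$, and $L_iv$ is a block of size $p-i\neq i$ with the same phase as $L_i$. So the base change of a block has endomorphism ring $k$, and a retract of a sum of such modules is again such a sum. All the claims now follow from the even case.
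\end{proof}

By (2), the modules of phases at least $a$ are closed under colimits and extensions, and those of phases at most $a$ under limits and extensions. So they define truncation functors, which give every module a natural filtration by depth. By (3), this filtration and its associated graded $\gr$ are symmetric monoidal functors. The functor $\gr$ is conservative. It takes values in the semisimple symmetric tensor category of graded pure modules.

\begin{lemma}\label{lem:hopf}
Let $H$ be a connected Hopf algebra of finite type in this category, graded by depth.
\begin{enumerate}
\item If the left socle of $H$ is nonzero in depth $j$, then $H$ vanishes in depths greater than $j$.
\item If $H$ is finite, then its deepest part $\Omega$ is invertible and the pairing $H\otimes H\to H\to\Omega$ is perfect.
\item Suppose that $H^\vee$ is commutative and $\Lambda\subset H^\vee$ is a Hopf subalgebra. Then $H$ is free over $H'=(H^\vee\otimes_\Lambda K)^\vee$, and $H\otimes_{H'}K=\Lambda^\vee$.
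\end{enumerate}
\end{lemma}

\begin{proof}
For (1), write $\psi$ for the coproduct and $\chi$ for the antipode. For $s$ in the socle, the Hopf algebra axioms give the identity of morphisms $(1\otimes a)\psi(s)=(\chi(a)\otimes1)\psi(s)$. Let $a$ have depth greater than $j$, and take the component whose first factor has depth $j$. On the left this is $s\otimes a$, and on the right it is zero. The tensor product of nonzero objects is nonzero, so (1) follows.

Statement (2) is the Larson--Sweedler theorem, which holds in braided tensor categories \cite{Takeuchi}. Statement (3) is the theorem of Milnor and Moore \cite[section 4]{MM}. Its proof uses only the splitting of exact sequences and induction on the grading.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} G.~Arone and M.~Mahowald. The Goodwillie tower of the identity functor and the unstable periodic homotopy of spheres. \emph{Invent. Math.} 135, 1999.

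\bibitem{BIKP} D.~Benson, S.~B. Iyengar, H.~Krause and J.~Pevtsova. Detecting nilpotence and projectivity over finite unipotent supergroup schemes. \emph{Selecta Math.} 27, 2021.

\bibitem{Bianchi} A.~Bianchi. String topology and graph cobordisms. \texttt{arXiv:2511.14978}, 2025.

\bibitem{BZ} A.~Bianchi and A.~Y. Zhang. Universal property of graph cobordisms. \texttt{arXiv:2601.03766}, 2026.

\bibitem{Fresse} B.~Fresse. Koszul duality of operads and homology of partition posets. \emph{Contemp. Math.} 346, 2004.

\bibitem{Galatius} S.~Galatius. Stable homology of automorphism groups of free groups. \emph{Ann. of Math.} 173, 2011.

\bibitem{GKRW} S.~Galatius, A.~Kupers and O.~Randal-Williams. Cellular $E_k$-algebras. \texttt{arXiv:1805.07184}, 2018.

\bibitem{GL} V.~Guirardel and G.~Levitt. The outer space of a free product. \emph{Proc. London Math. Soc.} 94, 2007.

\bibitem{HV} A.~Hatcher and K.~Vogtmann. Cerf theory for graphs. \emph{J. London Math. Soc.} 58, 1998.

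\bibitem{HVrational} A.~Hatcher and K.~Vogtmann. Rational homology of $\Aut(F_n)$. \emph{Math. Res. Lett.} 5, 1998.

\bibitem{Hepworth} R.~Hepworth. On the edge of the stable range. \emph{Math. Ann.} 377, 2020.

\bibitem{HL} R.~Hepworth and A.~Lahtinen. On string topology of classifying spaces. \emph{Adv. Math.} 281, 2015. \texttt{arXiv:1308.6169}.

\bibitem{Lahtinen} A.~Lahtinen. Higher operations in string topology of classifying spaces. \texttt{arXiv:1502.04141}, 2015.

\bibitem{LS} A.~Lahtinen and D.~Sprehn. Modular characteristic classes for representations over finite fields. \emph{Adv. Math.} 323, 2018.

\bibitem{May} J.~P. May. A general algebraic approach to Steenrod operations. In \emph{Lecture Notes in Math.} 168. Springer, 1970.

\bibitem{MW} H.~Miller and C.~Wilkerson. Vanishing lines for modules over the Steenrod algebra. \emph{J. Pure Appl. Algebra} 22, 1981.

\bibitem{MM} J.~W. Milnor and J.~C. Moore. On the structure of Hopf algebras. \emph{Ann. of Math.} 81, 1965.

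\bibitem{Nakaoka} M.~Nakaoka. Decomposition theorem for homology groups of symmetric groups. \emph{Ann. of Math.} 71, 1960.

\bibitem{Ostrik} V.~Ostrik. On symmetric fusion categories in positive characteristic. \emph{Selecta Math.} 26, 2020.

\bibitem{PPZ} R.~Pandharipande, A.~Pixton and D.~Zvonkine. Relations on $\overline{\mathcal M}_{g,n}$ via $3$-spin structures. \emph{J. Amer. Math. Soc.} 28, 2015.

\bibitem{QV} D.~Quillen and B.~B. Venkov. Cohomology of finite groups and elementary abelian subgroups. \emph{Topology} 11, 1972.

\bibitem{RW} O.~Randal-Williams. A chromatic approach to homological stability. \texttt{arXiv:2508.20629}, 2025.

\bibitem{SC} I.~Sadofschi Costa. The complex of partial bases of a free group. \texttt{arXiv:1711.09954}, 2017.

\bibitem{Takeuchi} M.~Takeuchi. Finite Hopf algebras in braided tensor categories. \emph{J. Pure Appl. Algebra} 138, 1999.

\bibitem{Teleman} C.~Teleman. The structure of 2D semi-simple field theories. \emph{Invent. Math.} 188, 2012.

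\bibitem{Wang} K.~Wang. Periodic families in the homology of $\mathrm{GL}_n(\F_2)$. \texttt{arXiv:2601.12431}, 2026.

\end{thebibliography}

\end{document}
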